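\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\F}{\mathbb F}
\newcommand{\ba}{\mathbf a}\newcommand{\bs}{\mathbf s}\newcommand{\bq}{\mathbf q}
\newcommand{\bg}{\mathbf g}\newcommand{\by}{\mathbf y}\newcommand{\bt}{\mathbf t}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\SL}{SL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[On the lower order terms in Manin's conjecture]{On the lower order terms in Manin's conjecture for del Pezzo surfaces}
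\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Manin's conjecture, Peyre's constant, del Pezzo surface, nef cone}

\begin{abstract}
For every split del Pezzo surface $S$ of degree $4\le d\le 7$ over $\Q$, we count the rational points of height at most $B$ outside the lines up to an error $O(B(\log B)^\varepsilon)$. The coefficients of all positive powers of $\log B$ are given by one closed formula. It pairs Peyre's factors $\alpha$ of the blow-downs of $S$ with the Taylor coefficients of a deformation of the Tamagawa number.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be the blow-up of $\PP^2_\Q$ in $9-d$ rational points in general position, where $1\le d\le7$. This is a split del Pezzo surface of degree $d$ and Picard rank $\varrho=10-d$. Write $U$ for the complement of its lines, $H$ for an anticanonical height, and
\[
N_{U,H}(B)=\#\{x\in U(\Q)\mid H(x)\le B\}.
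\]
Manin's conjecture \cite{FMT}, as refined by Peyre \cite{Pe}, asserts that
\[
N_{U,H}(B)\sim\alpha(S)\,\omega(S,H)\,B(\log B)^{\varrho-1}.
\]
Here $\omega(S,H)$ is a Tamagawa number and $\alpha(S)$ is the volume of a slice of the nef cone. Derenthal \cite{De} computed $\alpha(S)$ for split surfaces. Derenthal, Elsenhans and Jahnel \cite{DEJ} completed the list for all del Pezzo surfaces.

One expects more: up to a power saving, $N_{U,H}(B)/B$ should be a polynomial in $\log B$. Browning \cite[Section~2]{Br07} asked whether its lower coefficients can be understood from the geometry of $S$. We answer this for split surfaces of degree at least $4$ and all coefficients but the constant one. The geometric input turns out to be nothing more than the factors $\alpha$ of the surfaces dominated by $S$.

Fix adelic metrics on a basis of $\Pic(S)$, Lipschitz at the real place and locally constant at the primes. Extend them multiplicatively to all classes. They define $H$ and Peyre's measures $\omega_v$ on $S(\Q_v)$. Since $-K_S$ is primitive, its metric may be prescribed. For each line $E$, fix a section $x_E$ with divisor $E$ and put $\lambda_{E,v}=-\log\|x_E\|_v$.

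\begin{definition}\label{def:main}
Take one complex variable $s_E$ for each line. Put
\[
I_v(\bs)=\int_{S(\Q_v)}\prod_E\|x_E\|_v^{s_E}\,d\omega_v,
\]
\[
\omega(\bs)=I_\infty(\bs)\prod_E s_E\zeta(1+s_E)\cdot
\prod_p\Big(\big(1-\tfrac1p\big)^{\varrho}I_p(\bs)\prod_E\frac{1-p^{-1-s_E}}{1-p^{-1}}\Big).
\]
This is holomorphic at $0$ (Lemma~\ref{lem:hol}). Let $\sum_\ba\omega_\ba\bs^\ba$ be its Taylor series, so that $\omega_0=\omega(S,H)$.

Let $\ba$ be a multi-index with support $I$. If $|\ba|\le\varrho-1$ and the lines in $I$ are pairwise skew, let $S_I$ be the surface obtained by contracting them, and put
\[
\alpha_\ba=(-1)^{|\ba|-\#I}\,\frac{(\varrho-1-\#I)!}{(\varrho-1-|\ba|)!}\;\alpha(S_I).
\]
Otherwise put $\alpha_\ba=0$. Finally, let
\[
P_{S,H}(t)=\sum_{|\ba|\le\varrho-2}\alpha_\ba\,\omega_\ba\,t^{\varrho-1-|\ba|}.
\]
\end{definition}

\noindent
Our main result, Theorem~\ref{thm:main}, states that for $d\ge4$ and every $\varepsilon>0$,
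\begin{equation}\label{eq:main}
N_{U,H}(B)=\int_0^{\log B}P_{S,H}(t)\,e^t\,dt+O\big(B(\log B)^\varepsilon\big).
\end{equation}
For quartic surfaces, this gives five terms, the first of which is Peyre's.

For $d\ge6$, the surface is toric, and a complete expansion was obtained in \cite{dlB01}. For $d=5$, the leading term is due to de la Bret\`eche \cite{dlB02}; see also \cite{Br22,BDW}, and \cite{HBL} for non-split cases. For $d=4$, it was found for one surface in \cite{dlBB}, and \cite{BS} gives the order of magnitude whenever there is a conic bundle. We know of no published result on the second term for a smooth quartic del Pezzo surface.

The proof follows Peyre's idea \cite{Pe21} of recording all heights at once, which places each rational point in the nef cone. Away from finitely many rays, we count the points on a suitable ruled surface dominated by $S$. Switching between several fibrations is familiar from \cite{Br22,BS,HBL}. The lower order terms come from the faces of the cone, and these are the nef cones of the $S_I$.

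We do not prove \eqref{eq:main} for $d\le3$. There, Theorem~\ref{thm:low} gives the corresponding expansion on an explicit part of the nef cone.

Implied constants, and exponents written $O(1)$, may depend on $S$ and the metrics. Implied constants may also depend on $\varepsilon$ and on orders of differentiation. The divisor function is denoted by $\tau$.

\section{Del Pezzo surfaces}

For the geometry used here, see \cite{Ma}. We identify $\Pic(S)_\R$ with its dual through the intersection form, and write $\deg\beta=(-K_S,\beta)$. The metrics give a map $h\colon S(\Q)\to\Pic(S)_\R$ such that $(D,h(x))$ is the logarithmic height of $x$ with respect to $D$. Let
\[
\cH=\{\beta\mid\deg\beta=1\},\qquad
\Delta(\by)=\{\beta\in\cH\mid (E,\beta)\ge-y_E\text{ for all lines }E\}.
\]
Then $\Delta=\Delta(0)$ is a slice of the nef cone. Normalize the measure on $\cH$ so that $t^{\varrho-1}dt\,d\beta$ gives $\Pic(S)$ covolume $1$. With this choice, $\vol\Delta=\alpha(S)$. For a skew set $I$, we have $\Pic(S)=\Pic(S_I)\oplus\bigoplus_{E\in I}\Z E$, and $\Delta_I=\Delta\cap I^\perp$ is the polytope attached to $S_I$.

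For $x\in U(\Q)$, all $(E,h(x))$ are bounded below. Hence $h(x)$ lies at bounded distance from the nef cone. The next lemma is of a standard type, cf.~\cite{CLT}.

\begin{lemma}\label{lem:hol}
For some $\delta>0$, the function $\omega(\bs)$ is holomorphic where all $\Re s_E>-\delta$, with polynomial growth in vertical strips.
\end{lemma}

\begin{proof}
For small $\delta$, each $I_v$ is holomorphic there and bounded in vertical strips, by H\"older's inequality. For almost all $p$, there are $p^2+\varrho p+1$ residue discs, each of measure $p^{-2}$. A disc meeting only the line $E$ contributes $p^{-2}(p-1)/(p^{1+s_E}-1)$. The $O(1)$ discs meeting several lines contribute $O(p^{-2+O(\delta)})$. Hence
\[
I_p(\bs)=1+\varrho p^{-1}+\sum_E(p^{-1-s_E}-p^{-1})+O(p^{-3/2}),
\]
and the Euler product converges absolutely and uniformly.
\end{proof}

A \emph{ruled model} of $S$ is a contraction $S\to X$ of $n=8-d$ skew lines $E_1,\dots,E_n$, where $X$ is $\F_0=\PP^1\times\PP^1$ or $\F_1$, together with a ruling of $X$. Let $C$ be the class of a fibre and put $\chi=-K_S-2C$. If $X=\F_0$, define $C'$ and $\chi'$ in the same way from the other ruling. In this case,
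\[
\chi=2C'-\textstyle\sum_iE_i,\qquad \chi'=2C-\sum_iE_i.
\]
The classes $C-E_i$ and $C'-E_i$ are lines. Contracting $C-E_1$ instead of $E_1$ exchanges $\F_0$ and $\F_1$ and preserves $C$.

\begin{definition}
Fix $\eta>0$, to be chosen in Proposition~\ref{prop:box}. Let $\sigma>0$. A bounded subset of $\cH$ is \emph{$\sigma$-good} for a ruled model if, throughout the subset, $(\chi,\beta)\ge\sigma$, every uncontracted line $E$ has $(E,\beta)\ge\sigma$, and a fixed one of the following holds.
\begin{itemize}
\item[A)] $X=\F_0$ and $(\chi',\beta)\ge\sigma$.
\item[B)] $X=\F_1$ and $|(E_i,\beta)|\le\eta\sigma$ for all $i$.
\item[C)] $X=\F_0$, $n=4$ and $|(C-2E_i,\beta)|\le\eta\sigma$ for all $i$.
\end{itemize}
All subsets considered will lie in one fixed bounded neighbourhood of $\Delta$.
\end{definition}

\begin{prop}\label{prop:cover}
Let $d\ge4$.

{\rm a)} Every nef class $\beta$ has a ruled model with $X=\F_0$ and $(\chi,\beta),(\chi',\beta)\ge0$.

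{\rm b)} There are a finite set $\cZ\subset\Delta$ and $c>0$ with the following property. For $0<r<1$, there are smooth functions $\psi_0,\dots,\psi_J\ge0$ on $\cH$, with $J\ll\log(2/r)$ and $k$-th derivatives $O(r^{-k})$, whose sum is $1$ within distance $cr$ of $\Delta$. The support of $\psi_0$ lies within distance $O(r)$ of $\cZ$. For $j\ge1$, the support of $\psi_j$ is $\sigma_j$-good for some ruled model and some $\sigma_j\gg r$.
\end{prop}

\begin{proof}
a) Choose a contraction to $\PP^2$ for which $\beta=a\ell_0-\sum b_i\ell_i$, in the usual basis, has minimal $a$. Order $b_1\ge b_2\ge\dots\ge0$, with $b_i=0$ for $i>9-d$. Then $a\ge b_1+b_2+b_3$. For $d=7$, this is nefness; for $d\le6$, a quadratic transformation would otherwise lower $a$. Contract $\ell_0-\ell_1-\ell_2$ and the $\ell_i$ with $i\ge3$, and take $C=\ell_0-\ell_1$, $C'=\ell_0-\ell_2$. Then
\[
(\chi,\beta)\ge(\chi',\beta)=(a-b_1-b_2-b_3)+(b_2-b_4)+(b_2-b_5)\ge0.
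\]

b) Let $\beta\in\Delta$. The uncontracted lines are $\ell_1$, $\ell_2$, the other $\ell_0-\ell_i-\ell_j$ and, for $d=4$, the class $2\ell_0-\sum\ell_i$. All have $(E,\beta)\ge b_2$. There are three cases.

If $b_2>0$ and $(\chi',\beta)>0$, then $\beta$ is good of type A.

If $b_2>0$ and $(\chi',\beta)=0$, then $d=4$ and $\beta=-b_2K_S+(b_1-b_2)C$. So $(C-2E_i,\beta)=0$ and $(\chi,\beta)=2(b_1-b_2)$. Thus $\beta$ is good of type C unless $\beta=-K_S/4$.

If $b_2=0$, contract instead the $\ell_i$ with $i\ge2$. Unless $\beta$ is $\ell_0/3$ or $C/2$, it is the pull-back of an ample class on $\F_1$, hence good of type B.

Let $\cZ$ consist of the exceptions. Every other point of $\Delta$ is the centre of a ball that is $\sigma$-good for some $\sigma>0$. Moreover, the forms required to be small on that ball vanish at its centre.

Fix $z\in\cZ$. Only finitely many linear forms occur in the definition of goodness. Choose $r_0$ so that those not vanishing at $z$ have no zero within distance $2r_0$ of $z$, and no other point of $\cZ$ lies there. In this region, $\Delta$ is a cone with vertex $z$. Cover $\{\beta\in\Delta\mid r_0/2\le|\beta-z|\le r_0\}$ by finitely many balls of radius at most $r_0/8$ whose doubles are good in the above way. Forms required to be large are non-negative at $z$, and forms required to be small vanish at $z$. So the homothety with centre $z$ and ratio $2^{-k}$ takes these $\sigma$-good balls to $2^{-k}\sigma$-good balls.

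Use these images for $2^{-k}\ge r$, together with balls of radius $\asymp r$ about $\cZ$ and a fixed finite cover of the rest of $\Delta$. The doubled balls have bounded overlap, and the usual partition of unity has the stated properties.
\end{proof}

For $\psi$ smooth with good support, put $v_\psi(\by)=\int_{\Delta(\by)}\psi$. For small $\by$, only the inequalities attached to $E_1,\dots,E_n$ matter. These forms are part of an affine coordinate system on $\cH$, so $v_\psi$ is smooth near $0$. We extend the notation by linearity.

\begin{lemma}\label{lem:vol}
In Proposition~\ref{prop:cover}, put $\psi=\psi_1+\dots+\psi_J$. Then
\[
\partial^\ba v_\psi(0)=\alpha_\ba+O(r^{\varrho-1-|\ba|}).
\]
\end{lemma}

\begin{proof}
Let $I$ be the support of $\ba$. If $I$ is not skew, no model contracts it and the left side vanishes. Otherwise, let $\by$ be small and supported on $I$, and put $y=\sum y_E$. Differentiating $v_\psi$ once in each variable of $I$ gives the integral of $\psi$ over the face of $\Delta(\by)$ where $(E,\beta)=-y_E$ for $E\in I$.

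On the support of each $\psi_j$ with $j\ge1$, this face coincides with $(1-y)\Delta_I+\sum y_EE$. Indeed, if the model for $\psi_j$ does not contract all of $I$, both sets miss the support. If it does, both are cut out of the same affine space by $(E_i,\beta)\ge0$ for $E_i\notin I$. The derivative is therefore
\[
(1-y)^{\varrho-1-\#I}\int_{\Delta_I}(1-\psi_0)\Big((1-y)\beta+\sum y_EE\Big)\,d\beta.
\]
Apply the remaining $|\ba|-\#I$ derivatives at $0$. The term $1$ gives $\alpha_\ba$. The term $\psi_0$ gives an integrand $O(r^{\#I-|\ba|})$ on a set of volume $O(r^{\varrho-1-\#I})$.
\end{proof}

\section{Lattice points}

Fix pairwise non-proportional primitive binary linear forms $L_1,\dots,L_n$. For a tuple $\bq$ of positive integers, let
\[
\Lambda_\bq=\{z\in\Z^2\mid q_i\text{ divides }L_i(z)\text{ for all }i\}.
\]
We use two standard facts. First, a lattice $\Lambda\subseteq\Z^2$ contains $O(1+A/\det\Lambda)$ primitive vectors of $\Z^2$ in a symmetric convex set of area $A$. Second, by H\"older's inequality,
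\begin{equation}\label{eq:div}
\sum_{|z|\le R,\ \prod L_i(z)\ne0}\ \prod_i\tau(L_i(z))^k\ll_k R^2(\log2R)^{O_k(1)}.
\end{equation}

A \emph{weight of complexity $Y\ge2$} is a function on $\R^m\times\widehat\Z^m$ with two properties. In the first argument, it is supported in the ball of radius $Y$, bounded by $Y$ and $Y$-Lipschitz. It depends on the second argument only modulo an integer $M\le Y$. For $m=2$ and $R>0$,
\begin{equation}\label{eq:lat}
\sum_{0\ne z\in\Lambda}w(z/R,z)=R^2\int_{\R^2\times\widehat\Lambda}w+O\Big(\frac{Y^{O(1)}R}{\min\Lambda}\Big).
\end{equation}
Here $\min\Lambda$ is the first minimum and $\widehat\Z^2$ has volume $1$. If $YR\ge\min\Lambda$, this is the usual lattice point estimate on each coset of $M\Lambda$. Otherwise the sum is empty and the error absorbs the integral.

For primitive vectors, define the discrepancy
\[
D(T,\bq,w)=\sum_{z\in\Lambda_\bq\text{ primitive}}w(z/T,z)-T^2\int_{\R^2\times(\widehat\Lambda_\bq\cap\widehat\Z^2_{\rm prim})}w.
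\]
The following level of distribution goes back to Daniel \cite{Da} and Heath-Brown \cite{HB}.

\begin{lemma}\label{lem:level}
Let $T,Q_i\ge1$ and $Q=\prod Q_i$. With $w$ ranging over weights of complexity $Y$,
\[
\sum_{q_i\le Q_i}\sup_w|D(T,\bq,w)|\ll(Y\log 2TQ)^{O(1)}\,T\big(Q^{1/2}+\max Q_i\big).
\]
\end{lemma}

\begin{proof}
We have $\min\Lambda_\bq\le2Q^{1/2}$. Sum over the possible shortest vectors $z$, using \eqref{eq:div} and treating those with some $L_i(z)=0$ separately. This gives
\begin{equation}\label{eq:min}
\sum_{q_i\le Q_i}\frac1{\min\Lambda_\bq}\ll(\log2Q)^{O(1)}\big(Q^{1/2}+\max Q_i\big).
\end{equation}
Now remove primitivity by M\"obius inversion. We have $lz\in\Lambda_\bq$ exactly when $z\in\Lambda_{\bq'}$, where $q_i'=q_i/\gcd(q_i,l)$. Each $\bq'$ arises from at most $\tau(l)^n$ tuples $\bq$. By \eqref{eq:lat}, or trivially for $l>YT$, the error for given $l$ is
\[
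\ll Y^{O(1)}\min(T/l,T^2/l^2)/\min\Lambda_{\bq'}.
\]
Sum this using \eqref{eq:min}.
\end{proof}

In type C, there are four moduli of size about $T^{1/2}$, and Lemma~\ref{lem:level} just fails. Power savings at this threshold are known for sums of two squares along four linear forms \cite{BM}, and for the divisor function along $x^4+y^4$ \cite{LP}. We give a direct argument, based on the multiplicity principle of Sarnak and Xue \cite{SX}. Let $c_m$ denote the Ramanujan sum.

\begin{lemma}\label{lem:bil}
For $v_1,\dots,v_4\in\Z^2$, put $p_{ij}=\det(v_i,v_j)$ and $F=ap_{12}p_{34}+bp_{13}p_{42}$. Let $m\le V^2$ be squarefree and coprime to $2ab(a-b)$. Let $\mathcal V_i$ be any sets of primitive vectors of length at most $V$. Then
\[
\sum_{v_i\in\mathcal V_i}c_m(F(v_1,\dots,v_4))\ll V^8m^{-1/4+\varepsilon}.
\]
\end{lemma}

\begin{proof}
Let $p\mid m$. Consider the matrix $A=(c_p(F))$ with rows $(v_1,v_2)$ and columns $(v_3,v_4)$ in $\PP^1(\F_p)^2$. We show that its operator norm is $O(p^{7/4})$.

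In each row, $F=0$ is a curve $\Gamma$ of bidegree $(1,1)$, and $c_p(F)=p\mathbf 1_\Gamma-1$. For $v_1\ne v_2$, it is the graph of an automorphism with fixed points $v_1,v_2$ and multiplier $a/(a-b)\ne1$. For $v_1=v_2$, it is the union of the two fibres through $(v_1,v_1)$. Two such curves meet in at most two points unless the sets $\{v_1,v_2\}$ agree. So the entries of $AA^t$ are $O(p^2)$, apart from $O(p^2)$ entries of size $O(p^3)$. Hence $\operatorname{tr}(AA^t)^2\ll p^8$.

The matrix $A$ commutes with $\SL_2(\F_p)$, whose non-trivial irreducible representations have dimension at least $(p-1)/2$. So $A$ has norm $O(p^{7/4})$ on the orthogonal complement of the invariants. The invariants are spanned by $1$ and the indicator function of the diagonal. The image of the latter is pointwise $O(p)$. The image of $1$ is $O(p)$ off the diagonal and $O(p^2)$ on it. So the norm on the invariants is $O(p^{3/2})$.

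By taking tensor products, the matrix modulo $m$ has norm $O(m^{7/4+\varepsilon})$. Each class in $\PP^1(\Z/m\Z)$ contains $O(V^2/m)$ elements of $\mathcal V_i$. The four counting functions therefore have $\ell^2$-norm $O(V^2m^{-1/2})$, and the lemma follows.
\end{proof}

Put $\kappa(q)=\prod_{p\mid q}(1+1/p)^{-1}$.

\begin{prop}\label{prop:wall}
Let $n=4$. There is $\delta>0$ with the following property. Let $w$ be a weight of complexity $Y$ in six variables. Define $w_\bq$ by fixing the last four at $(\bq/\sqrt T,\bq)$. Assume that $w_\bq(z/T,\cdot)$ vanishes unless $|L_i(z)|\ge T/Y$ and $q_i\ge\sqrt T/Y$ for all $i$. Then
\[
\sum_\bq\kappa(q_1)\cdots\kappa(q_4)\,D(T,\bq,w_\bq)\ll Y^{O(1)}T^{2-\delta}.
\]
\end{prop}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor $O(Y^{O(1)}T^\varepsilon)$. We may assume that $Y$ is at most a small power of $T$. The parameters $Z$ and $N$ below are also small powers of $T$.

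The $p$-part of $\det\Lambda_\bq$ is the product of the two largest $p$-parts of the $q_i$, up to a bounded factor that is $1$ for almost all $p$. Let $\bq^*$ be the integer composed of the second largest $p$-parts. Comparison with an Euler product gives, for three or four moduli,
\begin{equation}\label{eq:det}
\sum_{q_i\le Y\sqrt T}\bq^*/\det\Lambda_\bq\lesssim1.
\end{equation}

\emph{Step 1: Removing primitivity and $\kappa$.} Expand primitivity by M\"obius inversion, and write $\kappa(q)=\sum_{l\mid q}\mu(l)\kappa(l)/l$. Truncating all five expansions at $Z$ costs $\lesssim T^2/Z$. This follows from the divisor bound for the sums and from \eqref{eq:det} for the integrals. The remaining divisibility conditions can be absorbed in the weight, at complexity $YZ^5$. At the expense of decreasing $\delta$, it thus suffices to prove the assertion with neither $\kappa$ nor primitivity. We do so, with a new parameter $Z$.

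\emph{Step 2: Small denominators.} Write the indicator function of $q_4\mid L_4(z)$ as
\[
\frac1{q_4}\sum_{m\mid q_4,\ m\le N}c_m(L_4(z))+R_{q_4}(z),\qquad
R_{q_4}(z)=\frac1{q_4}\sum_{m\mid q_4,\ m>N}c_m(L_4(z)).
\]
Apply \eqref{eq:lat} and \eqref{eq:min} to $\Lambda=\Lambda_{q_1,q_2,q_3}$. The first part then contributes $\lesssim N^{O(1)}T^{7/4}$ to the discrepancy.

The mean of $c_m(L_4)$ over a coset of $M\widehat\Lambda$ is at most $m$ in size, and vanishes unless $m$ divides all of $ML_4(\Lambda)$. The latter forces $m$ to divide a fixed multiple of $M(q_1,q_2,q_3)^*$. Also, the sum of $1/q_4$ over multiples of $m$ is $\lesssim1/m$. By \eqref{eq:det}, $R$ therefore contributes $\lesssim T^2/N$ to the integrals. It remains to bound
\[
\Sigma=\sum_\bq\ \sum_{z\in\Lambda_{q_1,q_2,q_3}}w_\bq(z/T,z)R_{q_4}(z).
\]
On the support of the weight, $|c_m(k)|\le\gcd(m,k)$ gives
\begin{equation}\label{eq:R}
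\sum_{q_4}|R_{q_4}(z)|\lesssim1,\qquad\sum_z|R_{q_4}(z)|\lesssim T^2/q_4.
\end{equation}
By the second bound, the $q_4$ with squarefull part exceeding $Z^2$ contribute $\lesssim T^2/Z$. We discard them.

\emph{Step 3: Pl\"ucker coordinates.} Choose non-zero integers $a_i$ with $a_1L_1+a_2L_2+a_3L_3=0$. Put
\[
(p_{12},p_{13},p_{14})=(q_1,q_2,q_3),\qquad
(p_{34},p_{42},p_{23})=\Big(\frac{a_1L_1(z)}{q_1},\frac{a_2L_2(z)}{q_2},\frac{a_3L_3(z)}{q_3}\Big).
\]
The tuples $(z,q_1,q_2,q_3)$ correspond to integral points on the Pl\"ucker quadric, subject to congruences to a fixed modulus. With $V=T^{1/4}$, all coordinates are non-zero and at most $Y^{O(1)}V^2$. Moreover, $a_4L_4=F$ in the notation of Lemma~\ref{lem:bil}, for fixed integers with $a_4ab(a-b)\ne0$.

A point of content $k$ comes from exactly $\sigma_1(k)=\sum_{l\mid k}l$ orbits of integral $2\times4$ matrices $(v_1,\dots,v_4)$ under $\SL_2(\Z)$. Thus $\Sigma$ is a sum over matrices whose rows satisfy $2|u\cdot u'|\le|u|^2\le|u'|^2$. Off the boundary of this region, the extra weight is $1/(2\sigma_1(k))$. By the first bound in \eqref{eq:R}, each of the following changes costs $\lesssim T^2/Z$.

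i) Discard the matrices with $|u|<V/Z$. There are $\lesssim R^2V^6$ matrices with $|u|\asymp R$. All remaining entries are at most $Y^{O(1)}ZV$.

ii) Discard the matrices having a column of content exceeding $Z^9$.

iii) Write $1/\sigma_1(k)=\sum_{l\mid k}\phi_l$, where $|\phi_l|\le1$, and truncate at $l\le Z$. This affects $\lesssim\sum_{k>Z}\sigma_1(k)(V^2/k)^4$ matrices.

iv) Cut the range into cubes of side $V/Z'$, where $Z'$ is a sufficiently large fixed power of $YZ$. Discard the cubes meeting the boundary of the region that remains after i). On each other cube and each residue class, replace $w$ by its value of least modulus.

We are left with $(YZ)^{O(1)}$ sums over product sets $\mathcal V_1\times\dots\times\mathcal V_4$, with coefficients $O(Y)$. We may arrange that all vectors in $\mathcal V_i$ have the same content $k_i\le Z^9$.

\emph{Step 4: Conclusion.} For $m\mid q_4$ with $m>N$, write $m=m_0m_1$. Here $m_1$ is the product of the primes that divide $m$ exactly once and do not divide $2a_4ab(a-b)k_1\cdots k_4$. Then $m_0\ll Z^{O(1)}$. Fix the $v_i$ modulo $a_4m_0$, divide them by $k_i$, and apply Lemma~\ref{lem:bil} to $m_1\le YV^2$. This gives
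\[
\Sigma\lesssim T^2\big(Z^{-1}+Z^{O(1)}N^{-1/4}\big).
\]
Take $N$ a small power of $T$ and $Z$ a small power of $N$.
\end{proof}

\section{The counting method}

In this section, $d\le7$ is arbitrary. Fix a ruled model, and let $P_i\in X(\Q)$ be the image of $E_i$. Represent points on the base of the ruling by primitive vectors $z$, and let $L_i$ vanish at the image of $P_i$. For $X=\F_0$, use $z'$ and $L_i'$ for the other ruling.

\begin{lemma}\label{lem:upper}
{\rm a)} If $X=\F_0$, the number of $x\in U(\Q)$ with $h(x)=\beta+O(1)$ is
\[
\ll e^{\sum(E_i,\beta)}\big(1+e^{(\chi,\beta)}\big)\big(1+e^{(\chi',\beta)}\big).
\]
In particular, it is $O(e^{\deg\beta})$ if $d\ge4$.

{\rm b)} A smooth fibre over $z$ contains
\[
\ll(\log2|z|)^n\prod_i\tau(L_i(z))\,\big(1+B/|z|^2\big)
\]
rational points of height at most $B$.
\end{lemma}

\begin{proof}
In b), too, we may assume that $X=\F_0$. For $x=(z,z')$, put
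\[
d_i=\gcd(L_i(z),L_i'(z')),\qquad
j_i=\big\lfloor-\log\max(|L_i(z)|/|z|,|L_i'(z')|/|z'|)\big\rfloor.
\]
Then $j_i\ge-O(1)$ and $d_ie^{j_i}\asymp e^{(E_i,h(x))}$. The $\gcd(d_i,d_k)$ are bounded for $i\ne k$, and so are all but one of the $j_i$. Given these data, the number of $z$ with $|z|\le T$ is therefore $O(1+T^2/\prod d_ie^{j_i})$. The same holds for $z'$.

In a), there are $O(e^{(E_i,\beta)})$ choices for $(d_i,j_i)$. The last assertion follows from Proposition~\ref{prop:cover}.a). In b), we have $d_i\mid L_i(z)$, $j_i\ll\log2|z|$ and $|z'|^2\ll B|z|^{-2}\prod d_ie^{j_i}$.
\end{proof}

Give $X$ its standard metrics. Let $h_X$ be the resulting height map and $\omega_X$ the Tamagawa measure on $X(\mathbb A)$, with convergence factors $(1-1/p)^2$. Choose a finite set $\mathcal S\ni\infty$ of places outside which the configuration has good reduction and all metrics come from the model.

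For $\xi\in X(\mathbb A)$, let $g_i(\xi)$ be the largest integer prime to $\mathcal S$ modulo which $\xi\equiv P_i$. It is finite almost everywhere. Put
\[
\lambda_i(\xi)=\sum_{v\in\mathcal S}\lambda_{E_i,v}(\xi_v),\qquad t_i(\xi)=\log g_i(\xi)+\lambda_i(\xi).
\]
Comparing the metrics on $S$ with those on $X$ gives
\begin{equation}\label{eq:h}
h(x)=h_X(x)+u(x)-\sum_it_i(x)E_i.
\end{equation}
Here $u$ is a function on $\prod_{v\in\mathcal S}S(\Q_v)$ with values in $\Pic(X)_\R$, Lipschitz at infinity and locally constant at the primes.

Let $\nu$ be the image of the measure $e^{\sum t_i-\deg u}\,\omega_X$ under $\bt\colon X(\mathbb A)\to\R^n$. Since $K_S=K_X+\sum E_i$, the factor $e^{\sum t_i-\deg u}$ is the product of the local densities of the Tamagawa measures of $S$ with respect to those of $X$. Hence, for $\Re s_i>0$,
\begin{equation}\label{eq:laplace}
\int e^{-\bs\cdot\bt}\,d\nu(\bt)=I_\infty(\bs)\prod_p(1-1/p)^2I_p(\bs)=\frac{\omega(\bs)}{s_1\cdots s_n}.
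\end{equation}
Here $s_i=s_{E_i}$, the other $s_E$ are zero, and we have used $\varrho=n+2$.

From now on, $\cL=\log B$.

\begin{prop}\label{prop:box}
Let $\eta$ be sufficiently small. Suppose that $\deg\beta=\cL$, that $\beta/\cL$ is $\sigma$-good, and that $W=B^\sigma$ is sufficiently large. Let $\Phi$ be a function on $\Pic(S)_\R$, supported at bounded distance from $\beta$, whose size and Lipschitz constant are at most $\cL^{O(1)}$. Then
\begin{multline*}
\sum_{x\in U(\Q)}\Phi(h(x))=\int_{\R^n}\int_{\Pic(X)_\R}(\Phi e^{\deg})\Big(\gamma-\sum t_iE_i\Big)\,d\gamma\,d\nu(\bt)\\
+O\big(\cL^{O(1)}BW^{-\eta/2}\big).
\end{multline*}
\end{prop}

\begin{proof}
Put $T=e^{(C,\beta)}$, $Q_i=e^{(E_i,\beta)}$ and $Q=\prod Q_i$. We may assume $Q_i\gg1$, since otherwise both sides vanish. Then $T\gg W$ and $T^2\le B/W$.

On an uncontracted line $E$, we have $(E,h(x))\le O(1)$. On $E_i$, we have $(C,h(x))=O(1)$. So $\Phi\circ h$ vanishes on all lines, and we may sum over all rational points in smooth fibres.

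Let $\mathfrak m$ be the sum of the Dirac masses at the pairs $(x,h_X(x))$ for these points. Let $\mathfrak m^*=\omega_X\otimes e^{\deg\gamma}d\gamma$. Both are measures on $X(\mathbb A)\times\Pic(X)_\R$. For $\bg$ prime to $\mathcal S$, put
\[
F_\bg(\xi,\gamma)=\Phi\Big(\gamma+u(\xi)-\sum_i(\log g_i+\lambda_i(\xi))E_i\Big).
\]
By \eqref{eq:h}, the sum and the integral in the statement are the integrals of $F_{\bg(\xi)}$ against $\mathfrak m$ and $\mathfrak m^*$.

\emph{Step 1: Truncation.} Let $K=W^\eta$. Choose a cut-off $0\le\theta\le1$ on the base of the ruling, depending on the places in $\mathcal S$. It vanishes if $z$ is within $1/K$ of a zero of some $L_i$ at some such place, and equals $1$ if all these distances exceed $2/K$. We take it $O(K)$-Lipschitz at infinity and defined modulo an integer of size $K^{O(1)}$ at the primes.

Let $\mathbf 1_\bq$ be the indicator function of the conditions $q_i\mid g_i(\xi)$. We replace $F_{\bg(\xi)}$ by
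\begin{equation}\label{eq:trunc}
\sum_{k_1,\dots,k_n\le K}\mu(k_1)\cdots\mu(k_n)\sum_\bg\theta F_\bg\mathbf 1_{(g_1k_1,\dots,g_nk_n)}.
\end{equation}
The difference is at most
\[
(1-\theta)|F_{\bg(\xi)}|+\sum_{\substack{g_im_i=g_i(\xi)\\ \max m_i>K}}\tau(m_1)\cdots\tau(m_n)|F_\bg|.
\]
We claim that this has integral $\ll\cL^{O(1)}BK^{-1/2}$ for both measures.

For $\mathfrak m$, all points involved have $|z|\asymp T$. The first term involves $O(T^2/K)$ values of $z$. In the second, $H(x)\ll B/K$, and each $x$ has multiplicity at most $\prod\tau(L_i(z))^2$. Lemma~\ref{lem:upper}.b), \eqref{eq:div} and Cauchy's inequality give the claim.

For $\mathfrak m^*$, fix the components of $\xi$ in $\mathcal S$. The event that $g_i(\xi)=g_im_i$ for all $i$ has measure $\ll\prod(g_im_i)^{-2}$. Also
\[
\int|F_\bg|e^{\deg\gamma}d\gamma\ll\cL^{O(1)}B\prod g_ie^{\lambda_i},
\]
and this vanishes unless $g_i\asymp Q_ie^{-\lambda_i}$. Summing over $\bg$ leaves $\cL^{O(1)}B\prod e^{\lambda_i}m_i^{-2}$. At each place, $e^{\lambda_i}$ grows like the inverse distance to $P_i$. So $\prod e^{\lambda_i}$ is integrable, and its integral over $\{\theta\ne1\}$ is $O(K^{-1/2})$. This proves the claim.

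\emph{Step 2: Lattice point counts.} Both $\F_0$ and $\F_1$ are quotients of $(\mathbb A^2\setminus0)^2$ by $\mathbb G_m^2$. Lifted to this torsor, $\mathfrak m$ becomes a quarter of the counting measure on pairs of primitive vectors. By the usual description of Tamagawa measures on toric varieties \cite{Sa}, $\mathfrak m^*$ becomes a quarter of the standard measure on $(\R^2\times\widehat\Z^2_{\rm prim})^2$.

Fix the $k_i$ in \eqref{eq:trunc} and put $q_i=g_ik_i$. Only pairwise coprime $q_i$ with $K^{-O(1)}\le q_i/Q_i\le K^{O(1)}$ occur. After rescaling the torsor coordinates, $\theta F_\bg$ is a weight of complexity $Y=(K\cL)^{O(1)}$. We show that the integral of $\sum_\bg\theta F_\bg\mathbf 1_\bq$ against $\mathfrak m-\mathfrak m^*$ is
\begin{equation}\label{eq:goal}
\ll Y^{O(1)}BW^{-\delta},
\end{equation}
with exponents independent of $\eta$. For small $\eta$, this completes the proof.

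\emph{Type A.} Put $T'=e^{(C',\beta)}$, so that $B=T^2T'^2/Q$. The function $\mathbf 1_\bq$ imposes $q_i\mid L_i(z)$ and $q_i\mid L_i'(z')$. By goodness, all of
\[
T'^2/Q,\quad T'/Q_i,\quad T^2/Q,\quad T/Q_i
\]
are at least $W$. For each $\bq$, there are at most $Y^{O(1)}T^2/Q$ vectors $z$. By Lemma~\ref{lem:level}, replacing the sum over $z'$ by the integral costs $Y^{O(1)}(T^2/Q)T'^2W^{-1/2}$. The same argument with the roles exchanged then replaces the sum over $z$. This gives \eqref{eq:goal}.

\emph{Type B.} Write the map to $\PP^2$ as $(z,y_0,y_1)\mapsto(y_0z:y_1)$. Put $R=e^{(E_0,\beta)}\ge W$, where $E_0$ is the negative section. The variables $z,y_0,y_1$ are rescaled by $T,R,TR$, all of which are $\gg W$. Since $Q_i\le K$, there are $K^{O(1)}$ tuples $\bq$, and $\mathbf 1_\bq$ can be absorbed in the weight. Counting primitive vectors in boxes and residue classes by M\"obius inversion gives an error $Y^{O(1)}B/W$.

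\emph{Type C.} Now $K^{-1/2}\le Q_i/\sqrt T\le K^{1/2}$. The sum over $z'$ is replaced by the integral exactly as in type~A. That integral equals $T'^2\prod\kappa(q_i)/q_i$ times a weight of complexity $Y^{O(1)}$ in $(z/T,\bq/\sqrt T)$. The conditions that $k_i\mid q_i$ and that $q_i$ is prime to $\mathcal S$ are included in this weight. Pairwise coprimality need not be imposed, since otherwise $\widehat\Lambda_\bq$ has no primitive vectors. The cut-off $\theta$ keeps $|L_i(z)|\gg T/K$. So Proposition~\ref{prop:wall} applies and bounds the remaining error by $Y^{O(1)}T'^2T^{-\delta}$. As $T'^2\le K^2B$ and $T\gg W$, we obtain \eqref{eq:goal}.
\end{proof}

\begin{prop}\label{prop:shell}
Fix $\varepsilon,A>0$, and let $\cL^{\varepsilon-1}\le r\le1$. Let $\psi\ge0$ be smooth on $\cH$, with $k$-th derivatives $O(r^{-k})$ and $\sigma$-good support, where $\sigma\gg r$. If $M$ is large in terms of $\varepsilon$ and $A$, then
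\begin{multline*}
\sum_{\substack{x\in U(\Q)\\ B/e<H(x)\le B}}\psi\Big(\frac{h(x)}{\log H(x)}\Big)\\
=\sum_{|\ba|<M}\omega_\ba\,\partial^\ba v_\psi(0)\int_{\cL-1}^{\cL}t^{\varrho-1-|\ba|}e^t\,dt+O_{A,M}(B\cL^{-A}).
\end{multline*}
\end{prop}

\begin{proof}
Approximate the indicator function of $(\cL-1,\cL]$ from above and below by functions $0\le f\le1$ with Lipschitz constant $\cL^{A+\varrho}$. This changes the main term by $O(B\cL^{-A})$, so it suffices to treat such an $f$.

Put $\Phi(\beta)=f(\deg\beta)\psi(\beta/\deg\beta)$. Cut $\Phi$ into $\cL^{O(1)}$ pieces with supports of bounded diameter and apply Proposition~\ref{prop:box}. The errors are negligible, since $\log W\gg\cL^\varepsilon$.

Write $G(\bt)$ for the integral of $\Phi e^{\deg}$ over the region where $(E_i,\beta)\ge t_i$ for all $i$. The main term is then $\langle\nu',G\rangle$, where $\nu'$ is the distribution $\partial_1\cdots\partial_n\nu$. Extend $v_\psi$ to all of $\R^n$ by using only the inequalities attached to the $E_i$. We have
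\[
G(-\by)=\int f(t)\,e^t\,t^{\varrho-1}v_\psi(\by/t)\,dt.
\]
Changing $\by$ amounts to translating $\psi$. So, uniformly on $\R^n$,
\begin{equation}\label{eq:G}
\partial^\ba G\ll B\cL^{\varrho-1}(r\cL)^{-|\ba|}\ll B\cL^{\varrho-1-\varepsilon|\ba|}.
\end{equation}

By \eqref{eq:laplace}, $\nu'$ has Laplace transform $\omega(\bs)$. Apply Laplace inversion to $\omega(\bs)\prod(1+s_i)^{-m}$, for a large fixed $m$, and shift contours using Lemma~\ref{lem:hol}. This shows that $\nu'=\prod(1+\partial_i)^m\phi$, where $\phi$ is continuous and decays exponentially.

By \eqref{eq:G}, we may thus replace $G$ by its Taylor polynomial of degree $M-1$ at $0$, with error $O(B\cL^{\varrho-1-\varepsilon M})$. Finally, $\langle\nu',(-\bt)^\ba\rangle=\ba!\,\omega_\ba$, which gives the formula.
\end{proof}

\section{Results}

\begin{theorem}[Surfaces of degree at least four]\label{thm:main}
Let $S$ be a split del Pezzo surface of degree $4\le d\le7$ over $\Q$. Then, for every $\varepsilon>0$,
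\[
N_{U,H}(B)=\int_0^{\log B}P_{S,H}(t)\,e^t\,dt+O\big(B(\log B)^\varepsilon\big).
\]
\end{theorem}

\begin{proof}
Consider first the points with $B/e<H(x)\le B$. Take $r=\cL^{\varepsilon-1}$ in Proposition~\ref{prop:cover}. For large $B$, the functions $\psi_j$ sum to $1$ at every $h(x)/\log H(x)$.

The points seen by $\psi_0$ have $h(x)$ in a union of $O((r\cL)^{\varrho-1})$ unit balls. By Lemma~\ref{lem:upper}.a), they number $O(B\cL^{\varrho\varepsilon})$.

Apply Proposition~\ref{prop:shell} to $\psi_1,\dots,\psi_J$ and add the results. By Lemma~\ref{lem:vol}, we may replace $\partial^\ba v_\psi(0)$ by $\alpha_\ba$, with an error
\[
\ll B(r\cL)^{\varrho-1-|\ba|}\ll B\cL^{\varrho\varepsilon}.
\]
The terms with $|\ba|\ge\varrho-1$ then contribute $O(B)$. So the number of points in this range is
\[
\int_{\cL-1}^\cL P_{S,H}(t)e^t\,dt+O(B\cL^{\varrho\varepsilon}).
\]
Sum over $B,B/e,B/e^2,\dots$ and rename $\varepsilon$.
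\end{proof}

By \cite[Theorem~4]{De}, the split surfaces of degrees $4,5,6,7$ have $\alpha=\frac1{180},\frac1{144},\frac1{72},\frac1{24}$. For $\F_1$ and $\F_0$, the values are $\frac16$ and $\frac14$. Table~\ref{tab} lists the resulting coefficients for quartic surfaces.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c||c|c|c|c|c|}
\hline
$\#I$ & $S_I$ & sets $I$ & $|\ba|=0$ & $1$ & $2$ & $3$ & $4$\\\hline\hline
$0$ & $S$ & $1$ & $\frac1{180}$ & & & & \\\hline
$1$ & degree $5$ & $16$ & & $\frac1{144}$ & $-\frac1{36}$ & $\frac1{12}$ & $-\frac16$\\\hline
$2$ & degree $6$ & $80$ & & & $\frac1{72}$ & $-\frac1{24}$ & $\frac1{12}$\\\hline
$3$ & degree $7$ & $160$ & & & & $\frac1{24}$ & $-\frac1{12}$\\\hline
$4$ & $\F_1$ & $80$ & & & & & $\frac16$\\\hline
$4$ & $\F_0$ & $40$ & & & & & $\frac14$\\\hline
\end{tabular}\vskip2mm
\caption{The coefficients $\alpha_\ba$ for split quartic del Pezzo surfaces}\label{tab}
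\end{table}

\begin{example}
Let $4\le d\le6$, and let $N_d=16,10,6$ be the number of lines. The above values satisfy $\alpha(S_{\{E\}})=(\varrho-1)d\,\alpha(S)/N_d$. Hence
\[
N_{U,H}(B)=\alpha(S)\,\omega(S,H)\,B(\log B+\Gamma-1)^{\varrho-1}+O\big(B(\log B)^{\varrho-3}\big),
\]
where
\[
\Gamma=\frac d{N_d}\sum_E\Big(\gamma_0-\bar\lambda_{E,\infty}+\sum_p\Big(\frac{\log p}{p-1}-\bar\lambda_{E,p}\Big)\Big).
\]
Here $\gamma_0$ is Euler's constant, and $\bar\lambda_{E,v}$ is the mean of $\lambda_{E,v}$ with respect to $\omega_v$. For almost all $p$, the term at $p$ equals
\[
\frac{((\varrho-1)p+1)\log p}{(p-1)(p^2+\varrho p+1)}.
\]
\end{example}

In lower degree, the method covers only part of the nef cone. Let $\Omega\subset\cH$ be the open set of classes that are $\sigma$-good of type A for some ruled model and some $\sigma>0$.

\begin{theorem}[Surfaces of arbitrary degree]\label{thm:low}
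Let $S$ be a split del Pezzo surface of degree $1\le d\le7$ over $\Q$. Let $\psi\ge0$ be smooth with compact support in $\Omega$. Then, for every $M\ge1$,
\begin{multline*}
\sum_{\substack{x\in U(\Q)\\ 2\le H(x)\le B}}\psi\Big(\frac{h(x)}{\log H(x)}\Big)
=\sum_{|\ba|<M}\omega_\ba\,\partial^\ba v_\psi(0)\int_1^{\log B}t^{\varrho-1-|\ba|}e^t\,dt\\
+O_{\psi,M}\big(B(\log B)^{\varrho-1-M}\big).
\end{multline*}
\end{theorem}

\begin{proof}
By a finite partition of unity, we may assume that $\psi$ has good support. Apply Proposition~\ref{prop:shell} with $r=1$ and sufficiently many terms, and sum over $B,B/e,\dots$. The terms with $|\ba|\ge M$ are absorbed in the error.
\end{proof}

\begin{remarks}
a) Theorem~\ref{thm:main} remains true for every non-empty open subset of $U$, since a curve other than a line has $O(B)$ points of height at most $B$. Removing a conic changes the count by a quantity of order $B$. So the constant coefficient depends on the open subset, and $P_{S,H}$ accounts for exactly those coefficients that do not.

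b) Formally, $P_{S,H}(t)$ arises by applying the differential operator $\omega(\partial/\partial\by)$ to the volume $t^{\varrho-1}\vol\Delta(\by/t)$. This is the shape of the Euler--Maclaurin formula of Khovanskii and Pukhlikov \cite{KP}, with $\omega$ in place of the Todd operator.

c) Rescaling the metrics so that $h$ is translated by a multiple of $-K_S$ leads to the identities
\[
\sum_{|\ba|=k}\frac{\alpha_\ba}{\ba!}=\binom{\varrho-1}{k}d^k\alpha(S),\qquad k\le\varrho-2.
\]
They provide a check on Table~\ref{tab}. For $k=2$, for instance, $-\frac{16}{72}+\frac{80}{72}=\frac{10\cdot16}{180}$.

d) For a cubic surface, the facets of $\Delta$ are the polytopes of quartic surfaces. The proof of Proposition~\ref{prop:cover} shows that $\Omega$ contains the boundary of $\Delta$ apart from finitely many segments. For $\ba\ne0$, the number $\partial^\ba v_\psi(0)$ depends only on $\psi$ near that boundary. We therefore expect \eqref{eq:main} for split cubic surfaces as well, at least with error $o(B\log B)$. However, $\Omega$ misses a neighbourhood of $-K_S/3$, and there our method does not even give the leading term.
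\end{remarks}

\end{document}
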